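# Parameterized Approximation of Cutwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Cutwidth we must order the vertices of an edge-weighted graph so that the heaviest cut between a prefix and the remaining vertices is as light as possible. The problem is NP-hard already on unweighted graphs of treewidth two and, to our knowledge, no constant-factor approximation was known for bounded treewidth. We settle its approximability on these graphs by giving a deterministic $(1+\epsilon)$-approximation that runs in time $2^{\tilde O((\mathrm{tw}/\epsilon)^2)}$ times a fixed polynomial in the input size. Under the ETH, an exponential dependence on some power of $1/\epsilon$ is necessary.

The scheme applies to any layout problem in which the cost of a prefix is a sum of non-negative local terms. It therefore also covers directed cutwidth, vertex-weighted pathwidth, and peak memory scheduling. The algorithm rounds the numbers stored by a dynamic program on a tree decomposition of logarithmic height. The new ingredient is a proof that $\tilde O(\sqrt{\log n})$ numbers per state suffice when $\mathrm{tw}$ and $\epsilon$ are fixed.

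## 1 Introduction

Cutwidth, also called Min Cut Linear Arrangement, is the following problem: given a graph with non-negative integer edge weights, place its vertices on a line so as to minimize the largest total weight of edges passing between two consecutive vertices. It is one of the basic graph layout problems, and we refer to [7] for its history.

In circuit design the objective counts the wiring tracks needed by a row of components. If the graph is acyclic and the order must be topological, it measures the memory needed to run a computation. The latter application has recently drawn attention to weighted instances with a tree-like structure [10].

For general graphs, a $\log^{1+o(1)}n$-approximation is known [2], and the Small Set Expansion hypothesis excludes every constant ratio [19]. Unweighted instances can be solved exactly on trees [20] and in FPT time parameterized by the optimum [17]. They can also be solved in polynomial time when both treewidth and maximum degree are bounded [18].

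Treewidth alone does not give exact algorithms. Monien and Sudborough [16] proved NP-hardness for trees with polynomially bounded weights, which implies NP-hardness for unweighted graphs of treewidth two. Very recently the problem was shown to be W[1]-hard parameterized by maximum degree, again at treewidth two [21]; see also [9] for recent work on its parameterized complexity. This leaves the question of how well Cutwidth can be *approximated* on graphs of bounded treewidth. The best polynomial-time ratio that we are aware of for this class is the $O(\log n)$ obtained by recursive bisection [13].

Our main result answers this question with an FPT approximation scheme parameterized by treewidth. There is no restriction on degrees, and weights may be given in binary. The proof uses only non-negativity and locality of the objective, so it yields the same result for the other problems in Table 1.

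Our starting point is the approximation scheme of Belmonte, Lampis, and Mitsou [3] for Defective Coloring, which builds on a technique of Lampis [12]. They balance a tree decomposition to height $O(\log n)$ and round every counter of a dynamic program to a power of $1+\delta$, where $1/\delta$ is polylogarithmic. The errors then stay small, and the table has $(\log n/\epsilon)^{O(\mathrm{tw})}$ entries, which is an FPT bound.

That argument needs a state to consist of few numbers. For Cutwidth, a state is a whole *sequence* of cut values. The usual compression by typical sequences [5, 17, 18] can leave $\Omega(\log n/\epsilon)$ values even after rounding, and the table size is then no longer FPT. Our technical contribution is to show that a $(1+\epsilon)$-approximate layout can always be certified by sequences of length only $O(\mathrm{tw}\cdot\epsilon^{-1}\sqrt{\log n}\log\log n)$. Once this is known, the method of [3] applies.

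Several of our tools are classical. The comparison of sequences by repeating entries comes from [5], and the division of a sequence into hills from [1, 14, 20]. Lemma 6 is an exchange argument of the kind used in these works and in [6]. What is new is the way we bound the length of the sequences (Lemmata 9–11).

| Problem | Exact solution | Approximation, parameter $\mathrm{tw}$ | Ref. |
|---|---|---|---|
| Cutwidth | NP-hard for $\mathrm{tw}=2$, or on weighted trees [16] | $1+\epsilon$ in FPT time | Thm 12 |
| | | No $2^{(1/\epsilon)^c}$ dependence for some $c>0$, under ETH | Prop 15 |
| Directed and topological cutwidth | | $1+\epsilon$ in FPT time | Cor 14 |
| Vertex-weighted pathwidth | NP-hard on trees [15] | $1+\epsilon$ in FPT time | Cor 14 |
| Peak memory scheduling | NP-hard on out-trees [10] | $1+\epsilon$ in FPT time | Cor 14 |

*Table 1: Overview of the results. For directed graphs, $\mathrm{tw}$ is the treewidth of the underlying undirected graph.*

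## 2 Definitions and Preliminaries

A *layout* $\pi$ of an $n$-element set $V$ is an ordering of $V$. For $0\le i\le n$, let $\pi_i$ be the set of its first $i$ elements.

An instance of **Bottleneck Layout** consists of $V$ and a list of *terms*. A term has a *scope* $S\subseteq V$ and a table that assigns a value in $\mathbb N\cup\{\infty\}$ to each subset of $S$. For $A\subseteq V$, let $f(A)$ be the sum over all terms of their value at $A\cap S$. The goal is to minimize the *width* $\max_i f(\pi_i)$. The *primal graph* joins two elements whenever they share a scope, and $\mathrm{tw}$ denotes its treewidth. Cutwidth is the case with one term per edge, equal to the weight of the edge if exactly one endpoint is in $A$, and to $0$ otherwise.

We use the following combination of Korhonen's treewidth approximation [11] with the balancing theorem of Bodlaender and Hagerup [4].

**Theorem 1** ([4, 11]). *Given an $n$-vertex graph of treewidth $\mathrm{tw}$, one can compute in time $2^{O(\mathrm{tw})}n^{O(1)}$ a rooted tree decomposition with $H=O(\log n)$ levels, at most two children per node, and at most $b=6\,\mathrm{tw}+6$ vertices per bag.*

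Fix such a decomposition of the primal graph. A node $t$ has a bag $B_t$ and a depth $d(t)\in\{0,\dots,H-1\}$. Let $V_t$ be the union of the bags in its subtree. Let $X_t$ be the intersection of $B_t$ with the parent's bag (empty at the root), and let $I_t=V_t\setminus X_t$.

Every scope is a clique, so we can assign each term to a node whose bag contains its scope. Let $g_t$ be the sum of the terms assigned to $t$, and $f_t$ the sum of the terms assigned in its subtree. We will use these standard facts:

- $V_t$ is the disjoint union of $B_t$ and the sets $I_{t'}$ of the children $t'$, and $B_t\cap V_{t'}=X_{t'}$.
- $f_t=g_t+\sum_{t'}f_{t'}$, where the sum is over the children of $t$.
- $f_t(A)$ depends only on $A\cap V_t$. The terms assigned outside the subtree of $t$ depend only on $A\setminus I_t$.

**Profiles.** An *$X$-profile* is a sequence of entries $(Y_0,a_0),\dots,(Y_p,a_p)$ with non-negative values $a_i$, where $\emptyset=Y_0\subseteq\dots\subseteq Y_p=X$ and $|Y_{i+1}\setminus Y_i|\le1$. Its *projection* to $X'\subseteq X$ replaces each $Y_i$ by $Y_i\cap X'$. The profile of a layout of $V_t$ is the $X_t$-profile that lists $(A\cap X_t,f_t(A))$ for all its prefixes $A$.

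We write $P\preceq P'$, and say that $P$ *fits under* $P'$, if entries of both profiles can be repeated in place so that they have equal length, corresponding sets are equal, and each value of $P$ is at most the corresponding value of $P'$.

**Runs.** Suppose each child $t'$ of $t$ has an $X_{t'}$-profile $P_{t'}$. A *run* of these profiles maintains a set $Y\subseteq B_t$ and a pointer into each $P_{t'}$, always at an entry whose set is $Y\cap X_{t'}$. It starts with $Y=\emptyset$ and all pointers at first entries, and ends with $Y=B_t$ and all pointers at last entries. Each step does one of the following:

- It advances one pointer by one entry and leaves $Y$ unchanged.
- It adds an element $u\in B_t\setminus Y$ to $Y$, and advances by one entry the pointers of exactly those children with $u\in X_{t'}$.

The *trace* of the run is the $B_t$-profile that lists, for each state, the set $Y$ and the sum of $g_t(Y)$ and the values under the pointers. We write $(P_{t'})\vdash_t P$ if some run has a trace whose projection to $X_t$ fits under $P$. The definition also applies to leaves, where there are no pointers.

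**Lemma 2.**

1. *The relation $\preceq$ is transitive and is preserved by projection.*
2. *If $(P_{t'})\vdash_tP$ and $P'_{t'}\preceq P_{t'}$ for every child $t'$, then $(P'_{t'})\vdash_tP$.*
3. *If each $P_{t'}$ is the profile of a layout of $V_{t'}$, then every run defines a layout of $V_t$ whose profile is the projection of the trace to $X_t$.*

Proofs not given in the main text appear in Appendix A.

## 3 Short Profiles for Near-Optimal Layouts

In this section we show that a good layout has a certificate made of short profiles. The argument is purely existential.

We describe a stretch of a layout by its two end values and by how far it climbs above its valleys. Such a description passes from a node to its children without being subdivided. It needs more detail only around the elements of $B_t\setminus X_t$, so its length grows *additively* with depth. Every $\sqrt H$ levels we discard the accumulated detail, at an additive cost of about $\epsilon W/\sqrt H$.

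The theorem is stated below. Section 3.1 gives the tools, Section 3.2 constructs the profiles, and Section 3.3 verifies their properties.

**Theorem 3.** *Let $0<\epsilon\le1$ and $W\ge1$, and suppose that there is a layout of width at most $W$. Then we can assign an $X_t$-profile $P_t$ to every node $t$ so that:*

1. *$P_t$ has at most $s=O(b\,\epsilon^{-1}\sqrt H\log(2H))$ entries.*
2. *$(P_{t'})\vdash_tP_t$, where $t'$ ranges over the children of $t$.*
3. *Every value of $P_t$ lies in $\{0\}\cup[1,6W]$. At the root, every value is at most $(1+6\epsilon)W$.*

### 3.1 Basic Tools

Among the layouts of width at most $W$, fix one, $\pi$, that minimizes $\sum_i f(\pi_i)$. We call $0,\dots,n$ *positions*, and think of the $i$-th element of $\pi$ as lying between positions $i-1$ and $i$. Put $c_t(i)=f_t(\pi_i)$, which is an integer in $[0,W]$.

**Definition 4** (Hills). Let $t$ be a node and $X\in\{X_t,B_t\}$. The elements of $X$ cut the positions into $|X|+1$ intervals, called *$X$-gaps*. The *excess* of a position $i$ in a gap $[a,a']$ is

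$$r_{t,X}(i)=c_t(i)-\max\Big\{\min_{a\le j\le i}c_t(j),\ \min_{i\le j\le a'}c_t(j)\Big\}\ \ge 0 .$$

A position with excess $0$ is *low* for $(t,X)$. A *hill* is an interval $[u,v]$ between two consecutive low positions of the same gap. Its *base* is $\beta=\max\{c_t(u),c_t(v)\}$ and its *height* is $\max_{u\le i\le v}c_t(i)-\beta$.

**Lemma 5.** *The following hold in each gap.*

1. *Both ends are low, and so is any position $z^\circ$ that minimizes $c_t$ in the gap. The values of $c_t$ at low positions are non-increasing up to $z^\circ$ and non-decreasing from $z^\circ$ on.*
2. *If $i$ is strictly inside a hill with base $\beta$, then $r_{t,X}(i)=c_t(i)-\beta>0$.*
3. *Let $z<z'$ be low, $Q=\max\{c_t(z),c_t(z')\}$, and $R=\max_{z\le i\le z'}r_{t,X}(i)$. Among the hills in $[z,z']$, the largest base is $Q$ and the largest height is $R$. In particular, $c_t\le Q+R$ on $[z,z']$.*

Our choice of $\pi$ ensures that the rest of the instance never interrupts a hill. As a consequence, excess can only decrease as we descend the tree.

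**Lemma 6.** *If $[u,v]$ is a hill for $(t,X_t)$ and $v>u+1$, then all elements between positions $u$ and $v$ belong to $I_t$.*

**Lemma 7.** *For every node $t$ we have $r_{t,B_t}\le r_{t,X_t}$. For every child $t'$ of $t$ we have $r_{t',X_{t'}}\le r_{t,B_t}$.*

Let $\lambda=1+\epsilon$. For a *slack* $e\ge0$, define the non-decreasing function

$$\phi_e(0)=0,\qquad \phi_e(R)=\lambda R+e\quad\text{for }R>0 .$$

**Definition 8** (Summaries). A *marking* for $(t,X)$ is a set $Z$ of low positions that contains both ends of every $X$-gap. A *segment* is an interval $[z,z']$ between two consecutive marks of the same gap. With $Q,R$ as in Lemma 5(3), its *peak* is $Q+\phi_e(R)$.

The *summary* $S(t,X,Z,e)$ is the $X$-profile that lists $(\pi_z\cap X,c_t(z))$ for the marks $z$ in increasing order, and contains one further entry $(\pi_z\cap X,\text{peak})$ between the two ends of each segment $[z,z']$.

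Note that a peak inflates $R$ by the factor $\lambda$, but does not inflate $Q$. When we pass from $X_t$ to $B_t$, some excess turns into base, and the inflation released in this way pays for most of the error in Lemma 10.

**Lemma 9** (Splitting). *A marking $Z$ for $(t,B_t)$ is also a marking for $(t',X_{t'})$, for every child $t'$. For every $e\ge 0$, the summaries $S(t',X_{t'},Z,e)$ have a run whose trace fits under $S(t,B_t,Z,e)$.*

**Lemma 10** (Refinement). *Let $Z$ be a marking for $(t,X_t)$ and let $\tau>0$. There is a marking $Z'$ for $(t,B_t)$ with*

$$|Z'|\le|Z|+O\big(b\,\epsilon^{-1}\log(2+\epsilon W/\tau)\big)$$

*such that, for every $e\ge0$, the projection of $S(t,B_t,Z',e)$ to $X_t$ fits under $S(t,X_t,Z,e+\tau)$.*

**Lemma 11** (Reset). *Let $\rho>0$. There is a marking $Z^*$ for $(t,X_t)$ with $O(b(1+W/\rho))$ marks such that*

$$S(t,X_t,Z^*,e)\preceq S(t,X_t,Z,e+\lambda\rho)$$

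*for every marking $Z$ for $(t,X_t)$ and every $e\ge0$.*

### 3.2 Construction

Set $L=\lceil\sqrt H\rceil$, $\tau=\epsilon W/H$, and $\rho=\epsilon W/L$.

**Slack.** Let $e_H=0$. For $d=H-1,\dots,0$, let $e_d=e_{d+1}+\tau+\lambda\rho$ if $L$ divides $d+1$, and $e_d=e_{d+1}+\tau$ otherwise.

**Markings.** Going down from the root, we define a marking $Z_t$ for $(t,X_t)$ and a marking $Z'_t$ for $(t,B_t)$.

1. If $L$ divides $d(t)$, let $Z_t$ be the marking $Z^*$ of Lemma 11. This case includes the root.
2. Otherwise, let $Z_t=Z'_p$, where $p$ is the parent of $t$. This is a marking by Lemma 9.
3. In both cases, obtain $Z'_t$ from $Z_t$ by Lemma 10.

**Profiles.** Let $P_t=S(t,X_t,Z_t,e_{d(t)})$.

### 3.3 Correctness

*Proof of Theorem 3.* A marking chosen in Step 1 has $O(bL/\epsilon)$ marks. Every $Z_t$ arises from such a marking by fewer than $L$ refinements, each of which adds $O(b\,\epsilon^{-1}\log(2H))$ marks. Since $P_t$ has at most $2|Z_t|$ entries, the first property follows.

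For the second property, let $d=d(t)$. Every child $t'$ satisfies

$$P_{t'}\preceq S(t',X_{t'},Z'_t,e_d-\tau).$$

If $L$ does not divide $d+1$, the two sides are equal. Otherwise, this is Lemma 11. By Lemma 9, the summaries on the right have a run whose trace fits under $S(t,B_t,Z'_t,e_d-\tau)$. By Lemma 10, the projection of that summary to $X_t$ fits under $P_t$. Parts 1 and 2 of Lemma 2 now give $(P_{t'})\vdash_tP_t$.

For the third property, observe that

$$e_d\le e_0\le H\tau+\lambda\rho H/L\le3\epsilon W .$$

The numbers $c_t(z)$, $Q$, and $R$ are integers in $[0,W]$. Hence every value is either $0$ or between $1$ and $W+\lambda W+3\epsilon W\le6W$.

Finally, let $t$ be the root, and apply Lemma 11 with $Z$ the set of all low positions. Each segment of $Z$ is a single hill, whose base $\beta$ and height $h$ satisfy $\beta+h\le W$. Therefore every value of $P_t$ is at most $\lambda W+e_0+\lambda\rho\le(1+6\epsilon)W$. ∎

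## 4 Approximation Schemes and a Lower Bound

We now turn Theorem 3 into an algorithm. The dynamic program tries all profiles with at most $s$ entries, and for each one it looks for a layout that fits under it. Following [3], we restrict the values to powers of $1+\delta$, for $\delta=\epsilon/H$. This costs a factor $1+\delta$ per level and leaves only polylogarithmically many choices per entry. Since $s$ grows roughly as $\sqrt{\log n}$, the table has size $n^{o(1)}$ for fixed $\mathrm{tw}$ and $\epsilon$.

### 4.1 Approximation Schemes

**Theorem 12.** *There is a deterministic algorithm which, given an instance $\mathcal I$ of Bottleneck Layout and $0<\epsilon\le1$, returns a layout of width at most $1+\epsilon$ times the optimum. With $\kappa=(\mathrm{tw}+2)/\epsilon$, its running time is*

$$2^{O(\kappa\sqrt{\log n}\,\log^2(\kappa\log n))}\,|\mathcal I|^{O(1)}\ \le\ 2^{O(\kappa^2\log^4\kappa)}\,|\mathcal I|^{O(1)} .$$

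*In particular, this holds for edge-weighted Cutwidth, where $\mathrm{tw}$ is the treewidth of the input graph.*

*Proof.* It suffices to achieve ratio $1+O(\epsilon)$. We may assume that $n\ge4$, that $\epsilon$ is below a small absolute constant, and that $1/\epsilon$ is an integer. If the optimum is infinite, any layout will do. Compute the decomposition of Theorem 1, and let $N\le2^H$ be its number of nodes.

**Scaling.** We try every $W_0=(1+\epsilon)^j/2$, for $j\ge0$, until $W_0$ exceeds the sum of all finite table entries. We return the best layout found. It is enough to find a layout of width $(1+O(\epsilon))W_0$ whenever the optimum is at most $W_0$. This also handles optimum $0$, since widths are integers and we try $W_0=1/2$.

Fix such a $W_0$. Put $\theta=\epsilon W_0/N$ and replace each $g_t$ by $\lceil g_t/\theta\rceil$. The new instance has a layout of width at most $W=N/\epsilon+N$. A layout of new width $\alpha W$ has original width at most $\alpha\theta W=\alpha(1+\epsilon)W_0$. From now on we work with the new instance.

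**The table.** Let $\delta=\epsilon/H$ and

$$\Sigma=\{0\}\cup\{(1+\delta)^j: j\ge0,\ (1+\delta)^j\le17W\}.$$

Call a profile *admissible* if it has at most $s$ entries, with $s$ as in Theorem 3, and all its values lie in $\Sigma$.

We process the nodes bottom-up. For each node $t$ and admissible $X_t$-profile $P$, we store at most one layout of $V_t$, whose profile fits under $P$. To find it, we try every choice of one stored layout per child, and test whether their profiles $P_{t'}$ satisfy $(P_{t'})\vdash_tP$. If they do, we store the layout given by Lemma 2(3). At the root, we return a stored layout of least width.

The test is a reachability question. A state consists of the set $Y$, the pointers of the run, and a pointer into $P$. It is allowed if the entry of $P$ has set $Y\cap X_t$ and has value at least the current value of the trace. A move performs a step of the run, advances the pointer into $P$, or does both. There are $O(2^bn^2s)$ states.

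**Approximation ratio.** Take the profiles $P_t$ of Theorem 3. Obtain $\widehat P_t$ by multiplying every value of $P_t$ by $(1+\delta)^{H-1-d(t)}$ and rounding up to $\Sigma$. Positive values are at least $1$, so entry by entry we have

$$(1+\delta)^{H-1-d(t)}P_t\ \le\ \widehat P_t\ \le\ (1+\delta)^{H-d(t)}P_t .$$

Since $6W(1+\delta)^H\le17W$, the rounding is well defined and $\widehat P_t$ is admissible.

Consider a run witnessing $(P_{t'})\vdash_tP_t$, and replace each $P_{t'}$ by $\widehat P_{t'}$. Because $g_t\ge0$ and $d(t')=d(t)+1$, each value of the trace grows by a factor of at most $(1+\delta)^{H-1-d(t)}$. Thus $(\widehat P_{t'})\vdash_t\widehat P_t$.

By induction and Lemma 2(2), the algorithm stores a layout for $\widehat P_t$ at every node $t$. The one stored at the root has width at most

$$(1+\delta)^H(1+6\epsilon)W\le(1+20\epsilon)W .$$

**Running time.** We have $|\Sigma|=O(H\epsilon^{-1}\log W)$ and $\log W=O(H+\log(1/\epsilon))$. An entry of a profile is determined by its value and by the element, if any, that it adds to the preceding set. The number of admissible profiles at a node is therefore at most

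$$\big((b+1)|\Sigma|+1\big)^s=2^{O(\kappa\sqrt{\log n}\,\log^2(\kappa\log n))}.$$

The running time is polynomial in this number and in $|\mathcal I|$, which proves the first bound.

For the second bound, put $y=\log n$. If $y>\kappa^3$, then

$$\kappa\sqrt y\log^2(\kappa y)=O(y^{5/6}\log^2y)=O(y).$$

If $y\le\kappa^3$, the AM–GM inequality gives

$$\kappa\sqrt y\log^2(\kappa y)\le y+\kappa^2\log^4(\kappa y)=y+O(\kappa^2\log^4\kappa).$$

In both cases, the term $O(y)$ in the exponent contributes only a polynomial factor. ∎

The first bound even lets $\epsilon$ tend to zero with $n$.

**Corollary 13.** *For every fixed treewidth, Cutwidth can be approximated in polynomial time within a factor $1+O((\log\log n)^2/\sqrt{\log n})$.*

We next record some other special cases.

- *Directed cutwidth* counts only the arcs that go from the suffix to the prefix.
- *Topological cutwidth* is the cutwidth of a DAG when the layout must be a topological order.
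- *Vertex-weighted pathwidth* asks for a path decomposition that minimizes the largest total weight of a bag.
- In *peak memory scheduling*, or weighted one-shot black pebbling, each vertex of a DAG is computed exactly once, while all its predecessors are in memory. A vertex occupies space equal to its weight until it is released, and the largest space in use is to be minimized.

**Corollary 14.** *Each of these four problems, with non-negative integer weights, has a $(1+\epsilon)$-approximation with the running time of Theorem 12, where $\mathrm{tw}$ is the treewidth of the underlying undirected graph.*

### 4.2 Limits of Approximation

The hardness result of [16] implies that the form of our dependence on $\epsilon$ is necessary, although it does not determine the exponent. Recall that the Exponential Time Hypothesis (ETH) rules out $2^{o(m)}$-time algorithms for 3-SAT formulas of size $m$ [8].

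**Proposition 15.** *Under the ETH, there is a constant $c>0$ such that Cutwidth on unweighted graphs of treewidth two has no $(1+\epsilon)$-approximation running in time $2^{(1/\epsilon)^c}n^{O(1)}$.*

## 5 Conclusions

We showed that Cutwidth, and every bottleneck layout problem with non-negative local costs, has an FPT approximation scheme parameterized by treewidth. Three questions seem natural. First, the square in the exponent $\tilde O(\kappa^2)$ comes from balancing the number of resets against the number of refinements between them. Can it be removed? Second, can the result be extended to clique-width, where a part of the graph interacts with the rest through large vertex classes instead of a small separator? Third, do short certificates also exist for layouts on trees, such as those that define weighted carving-width?

## A Omitted Material

### A.1 Omitted Proofs from Section 2

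*Proof of Lemma 2.* For part 1, suppose $P\preceq P'\preceq P''$. The two comparisons may repeat an entry of $P'$ different numbers of times. Repeat matched pairs in either comparison until these numbers agree, and then compose the comparisons. Projection keeps equal sets equal and does not change values.

For part 2, we replace the profiles one at a time. Let $\widetilde P'$ and $\widetilde P$ be the equally long sequences that witness $P'_{t'}\preceq P_{t'}$. A run using $P_{t'}$ gives a run using $\widetilde P$: whenever the pointer reaches an entry, it immediately steps through all copies of that entry. This only repeats entries of the trace. The same steps form a run using $\widetilde P'$, with values that are no larger. Deleting the steps between copies of an entry of $P'_{t'}$ gives a run using $P'_{t'}$, and this only removes repetitions from the trace. The new trace thus fits under the old one, and part 1 completes the argument.

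For part 3, a step that leaves $Y$ unchanged places the next element of some $I_{t'}$. Every other step places an element of $B_t$. Each element of $V_t$ is therefore placed exactly once, consistently with the layouts of the children. If $A$ is the set placed so far, the current value of the trace is $g_t(A)+\sum_{t'}f_{t'}(A)=f_t(A)$. ∎

### A.2 Omitted Proofs from Section 3

*Proof of Lemma 5.* At the left end of the gap, the first minimum in Definition 4 equals $c_t$, so this position is low. The right end is symmetric.

For $i\le z^\circ$, the second minimum equals $c_t(z^\circ)$, so the excess is $c_t(i)-\min_{a\le j\le i}c_t(j)$. Such a position is low exactly when it attains the running minimum from the left. The symmetric statement holds for $i\ge z^\circ$. This proves part 1.

Since $z^\circ$ is low, a hill $[u,v]$ lies on one side of it, say on the left. Then $\beta=c_t(u)$. The running minimum stays equal to $c_t(u)$ strictly inside the hill, because no position there is low. This proves part 2.

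By part 1, every low position in $[z,z']$ has value at most $Q$, so every base is at most $Q$. The first or last hill attains this bound. By part 2, the height of a hill is its largest excess. Part 3 follows. ∎

*Proof of Lemma 6.* Let $o(i)=f(\pi_i)-c_t(i)$. The hill contains no element of $X_t$, so each of its elements is either *inner* (in $I_t$) or *outer* (outside $V_t$). Only inner elements affect $c_t$, and only outer elements affect $o$.

Suppose that the hill contains an outer element. By Lemma 5(2), we have $c_t(u+1)>c_t(u)$ and $c_t(v-1)>c_t(v)$, so its first and last elements are inner. Choose $j\in[u,v]$ minimizing $o(j)$. Rearrange the elements of the hill into three groups, keeping the original order within each group: first the outer elements before position $j$, then all inner elements, and then the remaining outer elements.

Consider the element that originally ended the prefix $\pi_i$, where $u<i\le v$.

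- If it is inner, the prefix that it now ends has cost $c_t(i)+o(j)\le f(\pi_i)$.
- If it is outer, then $u<i<v$, and the prefix that it now ends has cost at most $\max\{c_t(u),c_t(v)\}+o(i)$. By Lemma 5(2), this is strictly less than $f(\pi_i)$.

All other prefixes are unchanged. The width is still at most $W$ and the sum of the prefix costs has decreased, contradicting the choice of $\pi$. ∎

*Proof of Lemma 7.* Each $B_t$-gap lies in an $X_t$-gap, and minima over smaller intervals can only be larger. This gives the first inequality.

For the second, suppose $r_{t',X_{t'}}(i)>0$. Then $i$ is strictly inside a hill $[u,v]$ for $(t',X_{t'})$. By Lemma 6, all elements of this hill belong to $I_{t'}$. Hence $[u,v]$ lies in one $B_t$-gap, and $c_t-c_{t'}$ is constant on it. Using Lemma 5(2) in the last step, we get

$$r_{t,B_t}(i)\ge c_t(i)-\max\{c_t(u),c_t(v)\}=c_{t'}(i)-\max\{c_{t'}(u),c_{t'}(v)\}=r_{t',X_{t'}}(i).\qquad∎$$

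In the next three proofs we check $\preceq$ separately between consecutive marks that the two sides have in common. We use the following immediate fact.

> **(★)** Consider a sequence of entries with a common set, whose first value is $a$, whose last value is $a'$, and all of whose values are at most $p$. It fits under the three entries with that set and with values $a,p,a'$.

*Proof of Lemma 9.* By Lemma 7, every mark is low for $(t',X_{t'})$. Since $X_{t'}\subseteq B_t$, the ends of the $X_{t'}$-gaps are marked. So $Z$ is a marking for each child.

We build a run that, for each $z\in Z$ in turn, reaches the state with $Y=\pi_z\cap B_t$ and all pointers at the entries for $z$. The value of the trace in this state is $c_t(z)$. Let $z<z'$ be consecutive marks.

Suppose first that they lie in different $B_t$-gaps. Then $z'=z+1$ and they are separated by some $u\in B_t$. If $u\notin X_{t'}$, then $u\notin V_{t'}$, and $[z,z']$ is a segment for $t'$ with $R=0$. Its three entries are identical, so we advance the pointer of $t'$ through them without changing the value of the trace. We then add $u$ to $Y$, which advances the remaining pointers.

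Suppose now that $[z,z']$ is a segment for $(t,B_t)$, with parameters $Q,R$. On this segment $g_t$ is constant. By Lemma 7, the peak of a child $t'$ is at most $\max\{c_{t'}(z),c_{t'}(z')\}+\phi_e(R)$. Call $t'$ *descending* if $c_{t'}(z')\le c_{t'}(z)$. We move the pointers through the segment one child at a time, taking the descending children first.

- While a descending child moves, the other child, if there is one, contributes at most its value at $z$. So the trace is at most $c_t(z)+\phi_e(R)$.
- While a child that is not descending moves, the other child contributes at most its value at $z'$. So the trace is at most $c_t(z')+\phi_e(R)$.

The trace thus never exceeds $Q+\phi_e(R)$, and (★) applies. If $t$ is a leaf, $c_t$ is constant on the segment and (★) applies directly. ∎

*Proof of Lemma 10.* By Lemma 7, the marks of $Z$ are low for $(t,B_t)$. Start $Z'$ with these marks and the ends of all $B_t$-gaps, which adds at most $2b$ marks.

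Let $J$ be a segment of $Z$, with parameters $Q,R$ for $(t,X_t)$. By (★), it suffices to ensure that all new entries within $J$ have value at most $Q+\phi_{e+\tau}(R)$. Entries for marks satisfy this because $c_t\le Q+R$ on $J$. If $J$ contains no element of $B_t$, it remains a segment, and its peak does not increase, by Lemma 7.

At most $b$ segments contain elements of $B_t$, and these elements cut them into at most $2b$ pieces in total. Consider such a piece of $J$. It is a single position or a union of hills for $(t,B_t)$. For a hill with base $\beta$, define

$$y=\max\{0,\beta-Q\},\qquad \text{class}=\big\lfloor\log_\lambda(1+\epsilon y/\tau)\big\rfloor .$$

There are $O(\epsilon^{-1}\log(2+\epsilon W/\tau))$ classes. By Lemma 5(1), the bases along the piece are first non-increasing and then non-decreasing. Each class therefore forms at most two maximal blocks of consecutive hills. We mark the ends of all these blocks, which gives the stated bound on $|Z'|$.

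It remains to bound the peak of a block. Let $y_{\max}$ be the largest $y$ among its hills, so that all its bases are at most $Q+y_{\max}$. Let its highest hill have height $h$, base $\beta$, and associated number $y$. If $h=0$, the peak is the largest base, which is at most $Q+R$. So assume $h>0$.

Lemma 7 gives $h\le R$, and in particular $R>0$. Lemma 5(3) gives $\beta+h\le Q+R$. Together these imply

$$h\le R-y .$$

The hills of the block have the same class, so $1+\epsilon y_{\max}/\tau\le\lambda(1+\epsilon y/\tau)$. Since $\lambda=1+\epsilon$, this means

$$y_{\max}\le\lambda y+\tau .$$

By Lemma 5(3), the peak of the block is at most

$$Q+y_{\max}+\lambda h+e\ \le\ Q+(\lambda y+\tau)+\lambda(R-y)+e\ =\ Q+\phi_{e+\tau}(R).\qquad∎$$

*Proof of Lemma 11.* Let $Z_0$ be the set of all low positions for $(t,X_t)$, and let $e'=e+\lambda\rho$. By Lemma 5(3) and (★), we have $S(t,X_t,Z_0,e')\preceq S(t,X_t,Z,e')$ for every marking $Z$. It therefore suffices to prove the lemma for $Z=Z_0$, whose segments are the hills.

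Assign to a hill of height $h$ the class $\lceil h/\rho\rceil$. In each gap, mark both ends and one position $z^\circ$ that minimizes $c_t$. Scan the hills to the left of $z^\circ$ from left to right, and mark the left end of each hill whose class exceeds that of all hills scanned before it. Treat the hills to the right of $z^\circ$ symmetrically. This produces $O(1+W/\rho)$ marks per gap, and defines $Z^*$.

Consider a segment $[z,z']$ of $Z^*$ to the left of $z^\circ$; the other side is symmetric. By Lemma 5(1), its parameter $Q$ is $c_t(z)$, which is also the base of its first hill. By construction, this first hill has the largest class in the segment. Let $h$ be its height. Either $R=h=0$, or $h>0$ and $R\le h+\rho$. In both cases,

$$Q+\phi_e(R)\le c_t(z)+\phi_{e'}(h),$$

and the right side is the peak of the first hill in $S(t,X_t,Z_0,e')$.

Match the two entries for $z$ with each other, and match these two peaks with each other. By Lemma 5(1), all remaining entries of $S(t,X_t,Z_0,e')$ up to $z'$ have value at least $c_t(z')$. We match all of them with copies of the entry for $z'$. ∎

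### A.3 Omitted Proofs from Section 4

*Proof of Corollary 13.* For large $n$, set $\epsilon=\Theta((\log\log n)^2/\sqrt{\log n})$ in the first bound of Theorem 12. For fixed $\mathrm{tw}$, the exponent is $O(\log n)$. ∎

*Proof of Corollary 14.* We express each problem as Bottleneck Layout. A constraint "$x$ precedes $y$" is a term with scope $\{x,y\}$ that equals $\infty$ on $\{y\}$ and $0$ otherwise.

For directed cutwidth, an arc $(u,v)$ gives a term equal to its weight on $\{v\}$ and $0$ otherwise. For topological cutwidth, we use the terms of Cutwidth and require $u$ to precede $v$ for every arc $(u,v)$. In both cases the primal graph is the underlying graph.

For the other two problems, replace each vertex $v$ by two elements $v^+$ and $v^-$, and require $v^+$ to precede $v^-$. Add a term with scope $\{v^+,v^-\}$ that equals the weight of $v$ on $\{v^+\}$ and $0$ otherwise.

- For pathwidth, require for each edge $uv$ that $u^+$ precedes $v^-$ and that $v^+$ precedes $u^-$. Layouts of finite width are then exactly the path decompositions that introduce or forget one vertex at a time, starting and ending with an empty bag. Every path decomposition can be put in this form without increasing the weight of its heaviest bag.
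- For peak memory, require for each arc $(u,v)$ that $u^+$ precedes $v^+$ and that $v^+$ precedes $u^-$. Layouts of finite width are then exactly the valid sequences of computations and releases.

In both cases the width is the objective value. Replacing $v$ by $v^+,v^-$ in every bag shows that the primal graph has treewidth at most $2\,\mathrm{tw}+1$. ∎

*Proof of Proposition 15.* By [16], Cutwidth is NP-hard on trees with polynomially bounded integer weights. Replace each edge of weight $w$ by $w$ parallel paths of length two. The resulting unweighted graph has treewidth at most two.

Its cutwidth is the same as that of the tree. Every cut that separates the endpoints of an original edge cuts each of the corresponding paths, so the cutwidth does not decrease. Placing each new vertex between its two neighbors shows that it does not increase.

Hence there is a constant $C$ such that a 3-SAT formula of size $m$ reduces in polynomial time to an unweighted instance of treewidth at most two with fewer than $m^C$ edges. A $(1+m^{-C})$-approximation solves this instance exactly. For $c<1/C$, an algorithm as in the statement would then decide 3-SAT in time $2^{o(m)}$. ∎
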